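\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\PP}{\mathbb P}\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\ad}{\mathbf A}
\newcommand{\cF}{\mathcal F}\newcommand{\cB}{\mathcal B}\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}\newcommand{\cE}{\mathcal E}\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}\newcommand{\cK}{\mathcal K}\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ht}{ht}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
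\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Plane quartics with a fixed bitangent]{Two-cover descent and the failure of the Hasse principle for plane quartics with a fixed bitangent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G30; Secondary 14G12, 14H45, 20G41}
\keywords{Descent, Selmer set, Hasse principle, genus 3 curve}

\begin{abstract}
Fix an irreducible binary quadratic form $q$. As $c$ ranges over integer polynomials of degree at most $3$, the plane quartics $q(x,y)^2+c(x,y)=0$ form a family dominating the moduli space of curves of genus $3$. We prove unconditionally that, ordered by weighted height, a positive proportion of these curves are everywhere locally soluble, while $100\%$ of them have no rational point. The obstruction comes from two-cover descent. The proof turns $2$-coverings into pairs of conjugate involutions of $E_6$, and counts these pairs.
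\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

A random curve of genus at least $2$ over $\Q$ is expected to have no rational points, although it often has points over every completion. For plane curves this is a conjecture of Poonen and Voloch \cite{PV}. The standard way to prove that a locally soluble curve $X$ has no rational points is descent: one shows that the set $\Sel^{(2)}(X)$ of everywhere locally soluble $2$-coverings of $X$ is empty. Bruin, Poonen and Stoll \cite[\S12.8--12.9]{BPS} made this practical for plane quartics. The experiments of Bruin and Lewis \cite{BL}, on quartics with rational bitangents, suggest that it succeeds very often; see also \cite{BC}.

Much less has been proved. Bhargava \cite{Bh} showed that a positive proportion of hyperelliptic curves of each genus $g\ge2$ violate the Hasse principle, and that the proportion without rational points tends to $1$ as $g\to\infty$; see also \cite{BGW}. These results do not give density $1$ in a fixed genus. Density $1$ is known in some special families, such as the genus-$1$ curves $y^2=Ax^4+Bx^2+C$ \cite[Theorem 1.6]{BH}. For plane quartics, the Selmer averages of Thorne \cite{Th1} and Laga \cite{La} concern families with a marked rational point.

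\subsection{Goal of this article}

We prove the full expected statement in a family of plane quartics with general moduli. Fix a binary quadratic form $q\in\Z[x,y]$ that is irreducible over $\Q$, for example $x^2+y^2$. For
\[
f=q(x,y)^2+c(x,y),\qquad c=\sum_{i+j\le3}c_{ij}x^iy^j\in\Z[x,y],
\]
let $X_f\subset\PP^2$ be the projective closure of $f=0$. We order these polynomials by the weighted height attached to rescaling $(x,y)$, namely
\[
\Ht(f)=\max|c_{ij}|^{1/(4-i-j)}.
\]
There are $\asymp N^{20}$ of them with $\Ht(f)\le N$.

\begin{theorem}\label{T:main}\hfill
\begin{enumerate}[\upshape(a)]
\item The set of $f$ for which $X_f$ is smooth and everywhere locally soluble has positive density.
\item The set of $f$ for which $X_f$ is smooth and $\Sel^{(2)}(X_f)=\emptyset$ has density $1$.
\end{enumerate}
In particular, $100\%$ of the curves $X_f$ have no rational point, and $100\%$ of the everywhere locally soluble ones violate the Hasse principle.
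\end{theorem}

The line at infinity is a bitangent of $X_f$. Over $\overline\Q$, every smooth quartic having a bitangent with distinct contact points can be put in this form, so the family dominates $\mathcal M_3$. Over $\Q$, every smooth quartic with a rational bitangent and no rational point is an $X_f$ for some $q$. We know of no earlier unconditional result of this kind for a linear family dominating $\mathcal M_g$ with $g\ge2$.

The reason for density $1$ is local. Modulo a prime $p$ that splits $q$, a contact point of the bitangent becomes a node with probability about $2/p$. This node has thickness $2$. As a result, if the Jacobian has full $2$-torsion over $\Q_p$, at most $34$ of the $64$ classes in $\Pic^1(X_{\Q_p})/2\Pic^0(X_{\Q_p})$ contain a point of $X$. Since $\sum1/p$ diverges, the expected size of $\Sel^{(2)}(X)$ tends to $0$. To turn this into a proof, we need three ingredients.
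\begin{itemize}
\item We attach to a $2$-covering a pair of Galois-conjugate involutions of $E_6$. Thorne \cite{Th2} related $2$-descent on \emph{pointed} quartics to the same symmetric variety, and asked about arithmetic applications. Our construction needs no rational point. It combines the period map of Looijenga \cite{Lo}, the bundles on del Pezzo surfaces of Friedman and Morgan \cite{FM}, and the Steinberg section \cite{St}, twisted as in \cite{Bo}.
\item The variety of involutions is not a vector space. Away from the cusp we count its rational points using the equidistribution theorem of Einsiedler, Margulis, Mohammadi and Venkatesh \cite{EMMV}. For an earlier use of symmetric varieties in arithmetic statistics, see \cite{SSS}.
\item We bound the cusp by a transversality argument, which needs no enumeration of cases.
\end{itemize}

\begin{remark}
Theorem~\ref{T:main} does not settle the conjecture of \cite{PV} for all ternary quartic forms. Our estimates are not uniform in $q$, and they use the weighted height.
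\end{remark}

\subsection{Road map to the rest of the article}

Section~\ref{S:notation} fixes notation. Section~\ref{S:cubic} recalls the geometry of the family. Section~\ref{S:inv} constructs the involutions, and Section~\ref{S:int} bounds their denominators. Section~\ref{S:vol} computes the local saving. Sections~\ref{S:trans} and~\ref{S:count} contain the counting argument, and Section~\ref{S:proof} proves Theorem~\ref{T:main}.

\section{Notation}\label{S:notation}

Let $K$ be the splitting field of $q$. For a $\Q$-algebra $R$, a bar denotes conjugation on $K\otimes R$. If $R$ is a $K$-algebra, we identify $K\otimes R$ with $R\times R$ and write its elements as pairs $(a,\bar a)$. Write $q=q_0uv$, where $q_0\in\Q^\times$ and $u$, $v=\bar u$ are linear forms over $K$.

Let $\cF\simeq\Aff^{10}$ be the space of polynomials $f$, and let $\cF^\circ$ be the open subset where $X=X_f$ is smooth. Homogenize $c$ to a cubic form, so that $X$ is given by $q^2+zc=0$, and write
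\[
c(x,y,0)=au^3+bu^2v+\bar buv^2+\bar av^3.
\]
The points of $X$ at infinity are $P_1=\{z=v=0\}$ and $P_2=\{z=u=0\}$. They are singular exactly when $a=0$ and $\bar a=0$, respectively. The remaining component of $\cF-\cF^\circ$ is the closure $\Delta$ of the locus of curves with an affine singular point. It is irreducible, being the closure of the image of an affine bundle over $\Aff^2$.

Let $J$ be the Jacobian of $X$. A \emph{$2$-covering} of $X$ is a $J[2]$-torsor over $X$ that is geometrically the pullback of $2\colon J\to J$. A point $P\in X(k)$ determines the $2$-covering $\xi_P$ to which it lifts. The fiber of $\xi_P$ above $P'\in X(k)$ is the torsor of halves of $P'-P$. Over a local field, $\xi_P$ is locally constant in $P$.

The letter $k$ denotes a field of characteristic $0$. A prime is \emph{large} if it exceeds a constant depending only on $q$. Our constructions are algebraic in families, and we spread them out over $\Z$ with finitely many primes inverted. The number of prime factors of $n$ is $\omega(n)$, and $C$ denotes a constant whose value may change.

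\section{Cubic surfaces}\label{S:cubic}

\subsection{The period}

Let $f\in\cF^\circ(k)$. The double cover $S\colon w^2=q^2+zc$ of $\PP^2$ is a del Pezzo surface of degree $2$. Its involution $\iota$ has fixed curve $X$. Above $z=0$ lie the exceptional curves $E=\{z=0,\,w=-q\}$ and $\iota E$, which meet at $P_1$ and $P_2$. The substitution $w=q+zr$ contracts $E$ to the point $(0:0:0:1)$ of the smooth cubic surface
\begin{equation}\label{E:cubic}
\Sigma\colon\quad zr^2+2q(x,y)r=c(x,y,z).
\end{equation}
The curve $\iota E$ maps onto the plane section $\Gamma=\Sigma\cap\{z=0\}$. This is an irreducible cubic with a node at $(0:0:0:1)$, and $u/v$ identifies its smooth locus with $\Gm$.

Let $\Pi=\Pic\Sigma_{\bar k}$, let $h$ be the hyperplane class, and let $\Lambda=h^\perp$. Then $\Lambda$ is a root lattice of type $E_6$; let $W$ be its Weyl group. Define $k$-tori $\widetilde T=\Hom(\Pi,\Gm)$ and $T=\Hom(\Lambda,\Gm)$. For a divisor $D$ avoiding the node, let $s(D)$ be the product of the values of $u/v$ on $D\cdot\Gamma$. This depends only on the class of $D$, and defines
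\[
s\in\widetilde T(K\otimes k),\qquad \bar s=s^{-1},\qquad s(h)=-\bar a/a.
\]
Let $t$ be the image of $s$ in $T(K\otimes k)$. Every root is a difference of two disjoint lines, which meet $\Gamma$ in distinct points. Hence $s$ is \emph{regular}: $\alpha(s)\ne1$ for all roots $\alpha$. Brackets denote $W$-orbits, and $\operatorname{disc}(t)=\prod_\alpha(1-\alpha(t))$.

Let $\cB$ be the smooth $\Q$-variety of tuples $(a,\bar a,b,\bar b,[s])$ with $a\bar a\ne0$ and $s(h)=-\bar a/a$, where conjugation acts on $s$ by inversion. The following is a case of the Torelli theorem of \cite{Lo}.

\begin{lemma}\label{L:torelli}
The map $\cF^\circ\to\cB$ is an isomorphism onto the locus where $s$ is regular. It extends to a morphism on $\{a\bar a\neq0\}$. Near a general point of $\Delta$, this morphism is an isomorphism taking $\Delta$ to the reduced divisor $\operatorname{disc}(t)=0$.
\end{lemma}

\begin{proof}
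Work over $\bar k$. The coefficients $a,\bar a,b,\bar b$ determine the plane curve $\Gamma$. The degree and $s$ determine the restriction map $\Pi\to\Pic\Gamma$. Use the standard basis $\ell,e_1,\dots,e_6$ of $\Pi$: embed $\Gamma$ in $\PP^2$ by $\ell|_\Gamma$, and blow up the six points $e_i|_\Gamma$. The points are in general position exactly when $s$ is regular. So each regular $s$ comes from a smooth cubic surface with plane section $\Gamma$, unique up to a transformation
\[
(x,y,z,r)\longmapsto(x+m_1z,\;y+m_2z,\;m_0z,\;r+m_3z).
\]
Exactly one such transformation gives the form \eqref{E:cubic}, as one sees from the terms divisible by $rz$. This proves the first claim.

Consider a valuation for which $f$ is integral and $a\bar a$ is a unit. The reduction of $\Gamma$ is irreducible, and the reduction of $\Sigma$ is smooth at its node, with tangent plane $z=0$. So no line of the reduction passes through the node, and $s$ takes unit values. By normality, the map extends to $\{a\bar a\ne0\}$.

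The blow-up construction also works in families near a general $s$ with $\alpha(s)=1$, where it gives a surface with one node, away from $\Gamma$. So the inverse map is regular there and takes such $s$ into $\Delta$. This proves the last claim.
\end{proof}

The natural $W$-cover of $\cB$ is geometrically irreducible. So the Galois group of $\Q(\cF)$ acts on $\Lambda$ through all of $W$.

\subsection{Degenerations}

In the chart $u=1$, the equation of $X$ near $P_1$ is
\begin{equation}\label{E:node}
az+(q_0^2v^2+bvz+c'z^2)+\text{higher terms}=0,
\end{equation}
where $c'$ is a coefficient of $c$. If $a=0$, then $\Gamma$ is the union of the line $e=\{v=z=0\}$ and a conic. If also $b^2\ne4q_0^2c'$, then $P_1$ is a node and $\Sigma$ is smooth along $e$. By Bertini's theorem, a general $f$ with $a=0$ satisfies
\begin{equation}\label{E:general}
\text{$\bar a\ne0$, \ $\Sigma$ is smooth, \ and the only singularity of $X$ is a node at $P_1$.}
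\end{equation}

\begin{definition}
Let $R$ be a complete discrete valuation ring whose fraction field contains $K$, and whose residue field is perfect of characteristic $0$ or large. Call $f\in\cF(R)$ \emph{transverse} if $a$ is a uniformizer and the reduction of $f$ satisfies \eqref{E:general}. Say that $f\in\cF(\Z_p)$ is \emph{transverse at $p$} if this holds for some embedding $K\to\Q_p$.
\end{definition}

\begin{lemma}\label{L:val}
Suppose that $f$ is transverse.
\begin{enumerate}[\upshape(a)]
\item The torus $T$ is unramified, and $\ord s(D)=-D\cdot e$ for all $D\in\Pi$. If a root $\alpha$ is orthogonal to $e$, then $\alpha(t)$ does not reduce to $1$.
\item The special fiber of the minimal regular model of $X$ consists of a genus-$2$ curve met by $P_2$ and a conic met by $P_1$, crossing at two geometric points.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The surface $\Sigma$ has good reduction. In the reduction, the $16$ lines disjoint from $e$ meet the residual conic away from $e$, where $u/v$ is a coordinate with values in $\Gm$. So the formula holds for these lines. It also holds for $h$, and together these classes span $\Pi\otimes\Q$. A root orthogonal to $e$ is a difference of two disjoint lines among the $16$, which gives the last claim.

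(b) By \eqref{E:node}, the total space has an ordinary double point at the node. One blow-up resolves it.
\end{proof}

For $P\in\Aff^2(k)$, let $\cF_P$ be the hyperplane $f(P)=0$.

\begin{lemma}\label{L:line}
A general line in $\cF_P$ through a given point of $\cF^\circ$ meets each geometric component of $\cF-\cF^\circ$ transversally, at general points, and $P$ is a smooth point of the corresponding curves.
\end{lemma}

\begin{proof}
Translation identifies $\cF_P\times\Aff^2$ with the universal affine curve over $\cF$. This curve is flat, and has reduced fibers above general points of these components. So the components cut out reduced divisors on $\cF_P$, whose general points are as described. Now apply Bertini's theorem.
\end{proof}

\section{Involutions of $E_6$}\label{S:inv}

\subsection{Pairs of conjugate involutions}

Let $\widetilde G$ be the pinned split reductive group whose character lattice is $\Pi\simeq\Z^{1,6}$, with the roots of $\Lambda$ and the coroots $D\mapsto-D\cdot\alpha$. Its derived group is simply connected. Let $G$ be its adjoint group, with Lie algebra $\fg$ and Borel subgroup $B=T_0U$. Let $\vartheta$ be the involution that inverts the maximal torus and acts on each simple $\mathrm{SL}_2$ as conjugation by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

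Let $V\subset\Aut G$ be the $G$-conjugacy class of $\vartheta$. It is a smooth affine variety of dimension $42$. The stabilizer $H_\theta$ of $\theta\in V$ is a form of $\mathrm{Sp}_8/\{\pm1\}$, and is a maximal subgroup of $G$. The group $B$ has finitely many orbits on $V$ \cite{Sp}. Define
\[
Y=\Res_{K/\Q}V_K,
\]
with its natural $G$-action. Over a field containing $K$, a point $\theta$ of $Y$ is a pair $(\theta_1,\theta_2)\in V\times V$. The \emph{invariant} of $\theta\in Y(k)$ is the image of $\theta\bar\theta\in G(K\otimes k)$ in $T_0/W$.

Suppose that $t=\theta_1\theta_2$ is \emph{strongly regular}, meaning that its centralizer is a maximal torus $T$. Each $\theta_i$ inverts $t$ and acts on $T$ through $-W$, so it inverts $T$. Geometrically, all involutions inverting $T$ are $T$-conjugate. Thus the points with invariant $[t]$ form one geometric orbit, with stabilizer $T[2]$.

We use the invariant volume forms on $G$, $H_\theta$ and $V$ given by the Killing form of $\fg$. Adelically they give the Tamagawa measures. Up to a nonzero constant,
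\begin{equation}\label{E:jac}
\text{the Jacobian of }\ G\times T_0\to V\times V,\ \ (g,t)\mapsto g\cdot(t\vartheta,\vartheta),\ \text{ is }\operatorname{disc}(t)^{1/2}.
\end{equation}
Indeed, write $t=r^2$ and let $e_\alpha$ be a root vector. Modulo $\fg^\vartheta$, the map $\Ad(r)^{-1}$ sends $e_\alpha+\vartheta e_\alpha$ to $\frac12(\alpha(r)^{-1}-\alpha(r))(e_\alpha-\vartheta e_\alpha)$.

\subsection{A base point}

Let $\lambda_1$ be the dominant cocharacter of $\widetilde G$ of the form $D\mapsto D\cdot(\text{a line})$. Number the simple roots as in Bourbaki, in such a way that $\lambda_1$ lifts the first fundamental coweight. Let $\sigma$ be the pinned automorphism acting on $\Pi$ as $-w_0$, and let $\lambda_6=\sigma\lambda_1$. Let $\epsilon$ be the central element $D\mapsto(-1)^{D\cdot h}$. Put
\[
\tau=\epsilon\,\lambda_1(a)^{-1}\lambda_6(\bar a)^{-1},\qquad\text{so that }h(\tau)=-\bar a/a.
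\]
Let $\gamma_i$ be the image of $\left(\begin{smallmatrix}-d_i&1\\-1&0\end{smallmatrix}\right)$ in the $i$th simple $\mathrm{SL}_2$, and put
\[
\gamma_-=\gamma_2\gamma_3\gamma_5,\qquad\gamma_+=\gamma_1\gamma_4\gamma_6,\qquad g=\tau\gamma_-\gamma_+.
\]

\begin{lemma}\label{L:steinberg}
For $f\in\cF^\circ(k)$ there are unique $d_1,\dots,d_6\in K\otimes k$ such that $g$ is geometrically conjugate to $s$. They are regular functions on $\{a\bar a\ne0\}$, and they are integral if $f$ is transverse. Moreover, $\bar\gamma_\pm=\sigma(\gamma_\pm)$ and $\bar g=\sigma(g)$.
\end{lemma}

\begin{proof}
We follow \cite[\S7]{St}. In a representation of $\widetilde G$, consider the diagonal block of $\gamma_j$ on the space of weight $\nu$. It vanishes if $\langle\nu,\alpha_j^\vee\rangle<0$. Otherwise it is an integer matrix times $d_j^{\langle\nu,\alpha_j^\vee\rangle}$. The simple roots are independent, so the block of $\gamma_-\gamma_+$ is the product of these blocks. For a fundamental representation with highest weight $\varpi_i$, this gives
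\[
\frac{\operatorname{tr}_i(g)}{\varpi_i(\tau)}=\pm d_i+\sum_{\nu<\varpi_i\text{ dominant}}n_\nu\,(\nu-\varpi_i)(\tau)\prod_jd_j^{\langle\nu,\alpha_j^\vee\rangle},\qquad n_\nu\in\Z.
\]
Each $(\nu-\varpi_i)(\tau)$ is a monomial in $a,\bar a$ with nonnegative exponents. The system is triangular when the $\varpi_i$ are ordered by height. So the equations $\operatorname{tr}_i(g)=\operatorname{tr}_i(s)$ have a unique solution, given by integer polynomials in $a$, $\bar a$ and the $\operatorname{tr}_i(s)/\varpi_i(\tau)$. Since $h(g)=h(s)$ and $s$ is regular, these equations say that $g$ is conjugate to $s$.

Regularity follows from Lemma~\ref{L:torelli}. In the transverse case, $\ord s$ lies in the $W$-orbit of $\ord\tau=-\lambda_1$ by Lemma~\ref{L:val}, so $\operatorname{tr}_i(s)/\varpi_i(\tau)$ is integral. The last claim follows from uniqueness, because $\bar\tau=\sigma(\tau)$ and $[\bar s]=[s^{-1}]=[\sigma s]$.
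\end{proof}

The involution $\vartheta$ inverts $\tau$ and each $\gamma_i$. The factors of $\gamma_+$ commute, as do those of $\tau\gamma_-$. So $\vartheta$ inverts both products, and
\[
\theta_0=\vartheta\circ\Ad(\gamma_+)
\]
is an involution inverting $g$, and hence inverting its centralizer. It commutes with $x\mapsto\sigma(\bar x)$. Let $G_0$ be the $k$-form of $G$ defined by the conjugation $x\mapsto\theta_0\sigma(\bar x)$ on $G(K\otimes k)$.

The group $G_0$ is an inner form split by $K$, and $\theta_0$ is defined over $k$. The new conjugation inverts $g$, just as $\bar s=s^{-1}$. So the centralizer of $g$ is a $k$-torus of $G_0$. It is identified with $T$ by any conjugation taking $g$ to $s$.

\subsection{From $2$-coverings to involutions}

Restriction of line bundles from $S$ to $X$ gives the classical isomorphism $\Lambda/2\Lambda\simeq J[2]$; see \cite[IX.1]{DO} or \cite{Th2}. With the Weil pairing, it identifies $T[2]$ with $J[2]$.

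Consider pairs $(\cT,\tilde\iota)$, where $\cT\to S$ is a $T$-torsor of type $\Lambda\hookrightarrow\Pic S_{\bar k}$, and $\tilde\iota$ is a lift of $\iota$ with $\tilde\iota(rx)=r^{-1}\tilde\iota(x)$ for $r\in T$. Since $\iota$ acts as $-1$ on $\Lambda$, such a pair exists over $\bar k$. It is unique up to isomorphism, and its automorphism group is $T[2]$. The fixed locus of $\tilde\iota$ is a reduction of $\cT|_X$ to $T[2]$, so it is a $2$-covering. Both kinds of objects are geometrically unique and have the same automorphisms. By Galois descent, pairs over $k$ are equivalent to $2$-coverings over $k$.

Given a $2$-covering $\xi$, take the corresponding pair. Since $\Lambda$ is orthogonal to $E\simeq\PP^1$, the sections of $\cT|_E$ form a $T$-torsor $\cE$ over $k$. Let
\[
G_\xi=\cE\times^TG_0,
\]
an inner form of $G$ containing $T$. Over $K\otimes k$ we have $\cE=\cT_{P_i}$, so $\tilde\iota$ induces a map $\tilde\iota_i\colon\cE\to\cE$. The pair $(\tilde\iota_i,\theta_0)$ defines an involution $\theta_i$ of $G_\xi$ that inverts $T$, and $\theta_2=\bar\theta_1$.

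The element $\tilde\iota_1\tilde\iota_2\in T$ is the gluing parameter of $\cT$ on the cycle $E\cup\iota E$, which is $t^{\pm1}$. We choose the sign convention for the type of $\cT$ so that it is $t$. Writing $\theta_\xi=\theta_1$, we have
\[
\theta_\xi\bar\theta_\xi=t.
\]
When $\xi=\xi_P$, we write $(G_P,\theta_P)$ for $(G_\xi,\theta_\xi)$.

\begin{lemma}\label{L:props}
Suppose that $k\supset K$.
\begin{enumerate}[\upshape(a)]
\item A $k$-point of the fiber of $\xi$ above $P_i$ gives an isomorphism $(G_0,T,\theta_0)\simeq(G_\xi,T,\theta_i)$. Any two isomorphisms $G_0\simeq G_\xi$ obtained in this way, with $i\in\{1,2\}$, differ by some $r\in T(k)$ with $r^2\in\{1,t,t^{-1}\}$.
\item The isomorphism class of $(G_\xi,\theta_\xi)$ is unchanged by translations of $(x,y)$, and by rotations $(u,v)\mapsto(\zeta u,\zeta^{-1}v)$ with $\zeta\in\mu_3(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Such a point is a point $\varepsilon_i\in\cE(k)$ fixed by $\tilde\iota_i$. If $\varepsilon_1=r\varepsilon_2$, then $\tilde\iota_1\tilde\iota_2\varepsilon_2=r^2\varepsilon_2$.

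(b) Translations preserve $a$ and $s$. Rotations preserve $a$, and multiply $s$ by the elements of the center $\mu_3$ of the derived group of $\widetilde G$. Write an element $\zeta$ of this center as $\zeta_+\zeta_-$, where $\zeta_+$ lies in the torus generated by the coroots $1,4,6$, and $\zeta_-$ in that generated by $2,3,5$. Then $\zeta_\pm\gamma_\pm\zeta_\pm$ has the same form as $\gamma_\pm$, with different $d_i$. We have
\[
\tau(\zeta_-\gamma_-\zeta_-)(\zeta_+\gamma_+\zeta_+)=\zeta^2\cdot\zeta_-g\zeta_-^{-1},
\qquad
\vartheta\circ\Ad(\zeta_+\gamma_+\zeta_+)=\zeta_-\theta_0\zeta_-^{-1}.
\]
So the triples $(G_0,T,\theta_0)$ attached to $s$ and $\zeta^2s$ are isomorphic. The rest of the construction depends only on $(S,\iota,E,P_1,P_2)$ and $\xi$.
\end{proof}

\section{Integral models}\label{S:int}

We say that $(G_P,\theta_P)$ \emph{extends} over a ring $R$ if $G_P$ has a reductive model over $R$ such that $\theta_P$ extends over $\cO_K\otimes R$. This holds when $X$ has good reduction and the residue characteristics are $0$ or large, since the whole construction can then be made over $R$.

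\subsection{Primes not dividing $a\bar a$}

\begin{lemma}\label{L:nodal}
Let $R$ be a complete discrete valuation ring with residue characteristic $0$. Suppose that $f\in\cF(R)$ meets $\Delta$ transversally at a general point, and that $P\in X(R)$ does not reduce to the node. Then $(G_P,\theta_P)$ extends over $R$.
\end{lemma}

\begin{proof}
Let $R'$ be the completed strict henselization of $R$, with fraction field $F'$. The special fiber is irreducible, so $P_i-P$ is an $R'$-point of the semiabelian scheme $\Pic^0$. It is therefore divisible by $2$. So Lemma~\ref{L:props}(a) gives isomorphisms $G_0\simeq G_P$ over $F'$. Since $\theta_0$ and $g$ are integral, each gives a model of $G_P$ to which $\theta_1$ and $\theta_2$ extend. The Galois group permutes these models, so it suffices to show that they coincide. By Lemma~\ref{L:props}(a), this follows if every bounded element of $T(F')$ lies in $G_0(R')$.

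By Lemma~\ref{L:torelli}, exactly one pair of roots $\pm\alpha$ is trivial on the reduction of $t$, and $\operatorname{disc}(t)$ has valuation $1$. Lifting the Jordan decomposition of its reduction, we see that $g$ lies in a Levi subgroup $L\subset G_0$ over $R'$ with roots $\pm\alpha$. Neither $\alpha$ nor $\alpha^\vee$ is divisible by $2$, so $L\simeq\mathrm{GL}_2\times\Gm^4$. The $\mathrm{GL}_2$-component $g_1$ of $g$ has discriminant of valuation $1$, so $R'[g_1]$ is a maximal order. Thus the maximal bounded subgroup of $T(F')$ is $R'[g_1]^\times\times(R'^\times)^4$, which lies in $L(R')$.
\end{proof}

The next proof uses purity in the manner of \cite{RT} and \cite{La}.

\begin{proposition}\label{P:good}
Let $p$ be large. Let $f\in\cF(\Z_p)\cap\cF^\circ(\Q_p)$ with $a\bar a\in\Z_p^\times$, and let $P\in X(\Q_p)$. Then $(G_P,\theta_P)$ extends over $\Z_p$.
\end{proposition}

\begin{proof}
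Moving $P$ slightly, we may assume that it is affine. Consider the curves $q^2+z(c+\eta c_1)=0$, where $\eta$ is a variable and $c_1$ is a cubic form over $\Z_p$ vanishing at $P$. As $c_1$ varies, the only base points modulo $p$ are $P$, $P_1$ and $P_2$, and a general member is smooth at them. In characteristic $0$, Bertini's theorem shows that every such system has a smooth member. This is a first-order statement, so it also holds for large $p$. Hence we can choose $c_1$ so that the general member of the pencil is smooth modulo $p$, and so that over $\Q_p$ the pencil is as in Lemma~\ref{L:line}.

Let $R=\Z_p[\eta]_{(p,\eta)}$, in which $a\bar a$ is a unit. At each prime of height $1$, either there is good reduction or Lemma~\ref{L:nodal} applies. So $(G_P,\theta_P)$ extends over the punctured spectrum of $R$. Torsors under a reductive group extend across the closed point of a regular local ring of dimension $2$ \cite[Th\'eor\`eme 6.13]{CS}. So $G_P$ extends over $R$. Then $\theta_P$ extends too, since $V$ is affine. Now set $\eta=0$.
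\end{proof}

\subsection{Primes dividing $a\bar a$}

For transverse $f$, say that $P$ has \emph{type $i$} if it meets the same component of the regular model as $P_i$.

\begin{proposition}\label{P:bad}
Suppose that $f\in\cF(R)$ is transverse and that $P\in X(R)$ has type $i$. Then $G_P$ has a unique reductive model over $R$ to which $\theta_i$ extends and in which $T$ extends to a maximal torus.
\end{proposition}

\begin{proof}
Work in the Bruhat--Tits building over the completed maximal unramified extension $F'$, which splits $T$. By Lemma~\ref{L:val}, $g$ translates the apartment of $T$ in the building of $G_0$ by a minuscule coweight. By Lemma~\ref{L:steinberg}, $g\in\tau G(R)$. So $g$ moves the standard hyperspecial vertex $o$ by this same distance, which is the minimal displacement.

The points of minimal displacement lie in the extended building of the Levi subgroup centralizing the coweight, above the fixed points of $t$ in its reduced building. No root of this Levi subgroup is trivial on the reduction of $t$, so these fixed points form the apartment of $T$ \cite[3.6.1]{Ti}. Hence $o$ lies in the apartment of $T$. Since $\theta_0$ is integral and inverts $T$, the vertex $o$ is its unique fixed point in that apartment.

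The class $P_i-P$ lies in the identity component of the N\'eron model, so it is divisible by $2$ over $F'$. By Lemma~\ref{L:props}(a), $(G_P,T,\theta_i)\simeq(G_0,T,\theta_0)$ over $F'$. Thus $\theta_i$ has a unique fixed point in the apartment of $T$, and this point is hyperspecial. By uniqueness it is Galois-invariant, so it defines the required model.
\end{proof}

\subsection{Splitting the group}

\begin{proposition}\label{P:split}
If $k$ is a completion of $\Q$ and $P\in X(k)$, then $G_P$ is split. If $f\in\cF^\circ(\Q)$ and $\xi\in\Sel^{(2)}(X)$, then $G_\xi$ is split.
\end{proposition}

\begin{proof}
The second claim follows from the first by the Hasse principle for adjoint groups \cite[Theorem 6.22]{PR}.

Over $\Q_p$, an inner form of $G$ is determined by its Tits class in $\operatorname{Br}(\Q_p)[3]$. Over $K\otimes\Q_p$, the group $G_P$ is a twist of $G$ by a $T[2]$-torsor. Since $T[2]$ lifts to the simply connected group, the Tits class dies over $K\otimes\Q_p$. It is therefore zero.

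Now let $k=\R$; we may assume that $P$ is affine. By Lemma~\ref{L:torelli} there exists $f'\in\cF^\circ(\R)$ whose torus $T$ is split. Its surface $S$ is a blow-up of $\PP^2_\R$, so $S(\R)$ is connected. Hence $X_{f'}(\R)\ne\emptyset$, since otherwise the sign of $w$ would disconnect $S(\R)$. After a translation, $f'\in\cF_P$. The group attached to $(f',P)$ contains a split maximal torus, so it is split.

Join $f$ and $f'$ by lines to a general point of $\cF_P(\R)$. By Lemmas~\ref{L:line} and~\ref{L:nodal} and Proposition~\ref{P:bad}, $G_P$ extends to a reductive group scheme across every real point of these lines. Its real fibers are therefore all isomorphic.
\end{proof}

Thus each $\xi\in\Sel^{(2)}(X_f)$ gives a $G(\Q)$-orbit in $Y(\Q)$ with invariant $[t]$. Similarly, each $P\in X(\Q_p)$ gives a $G(\Q_p)$-orbit in $Y(\Q_p)$. In the situation of Proposition~\ref{P:good}, the latter orbit meets $Y(\Z_p)$.

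\section{Local volumes}\label{S:vol}

In this section, $p$ is a large prime that splits in $K$, so $Y(\Q_p)=V(\Q_p)^2$. Implied constants are independent of $p$. Let $V_p^*$ be the set of involutions $t\theta'$, where $\theta'\in V(\Z_p)$ inverts a maximal torus $T$ of $G_{\Z_p}$, and $t\in T(\Q_p)$ has as its valuation a nonzero minuscule coweight. Put
\[
\cU_p=\bigl(V_p^*\times V(\Z_p)\bigr)\cup\bigl(V(\Z_p)\times V_p^*\bigr).
\]

\begin{lemma}\label{L:p8}
The set $V_p^*$ consists of $O(1)$ orbits of $G(\Z_p)$. For $\theta\in V_p^*$, the group $H_\theta(\Q_p)\cap G(\Z_p)$ has volume $\asymp p^{-8}$. Consequently $\vol(\cU_p)\ll p^8$.
\end{lemma}

\begin{proof}
There are boundedly many possibilities for the conjugacy class of $T$, for $\ord t$, and for a class in $T(\Z_p)$ modulo squares. This gives the first claim.

The vertices $o$ and $\theta o$ span an edge. The group in question consists of the $\Z_p$-points of the $\theta$-fixed subscheme of the parahoric group scheme of this edge. That subscheme is smooth, its special fiber has $\asymp p^{36}$ points, and its Lie algebra is $\fg^\theta\cap\fg(\Z_p)$. After an unramified extension, this lattice has an orthogonal basis of vectors $e_\alpha+\theta e_\alpha$, one for each pair $\pm\alpha$, whose norms have valuation $|\ord\alpha(t)|$. These valuations sum to $16$. So the volume is $\asymp p^{-8}$, and the orbit of $\theta$ has volume $\asymp p^8$.
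\end{proof}

Let $n_p=\#\mu_3(\Q_p)$, let $\rho=1-2^{-13}$, and let
\[
\cK_p=\{(g_1,g_2)\in G(\Z_p)^2:g_1\equiv g_2\bmod p\}.
\]

\begin{proposition}\label{P:saving}
Fix $a\in K\otimes\Z_p$ with $\ord_p(a\bar a)=1$. There is a $\cK_p$-stable subset $\cS_p(a)\subset\cU_p$ with
\[
\vol(\cS_p(a))\le\rho\,p^8/n_p
\]
that meets the orbit of $\theta_P$ whenever $f$ is transverse at $p$, has coefficient $a$, and $P\in X_f(\Q_p)$.
\end{proposition}

\begin{proof}
Let $\cS'$ be the set of points of $Y(\Q_p)$ obtained from such $(f,P)$ by identifying the model of Proposition~\ref{P:bad} with $G_{\Z_p}$, so that the invariant is $[t]$. Then $\cS'\subset\cU_p$. Each $\xi_P$ contributes one $G(\Z_p)$-orbit, with stabilizer $T[2](\Q_p)=J[2](\Q_p)$.

\emph{Step 1: counting classes.} By Lemma~\ref{L:val}(b), the component group of $J$ is $\Z/2\Z$, generated by $P_1-P_2$. Recall that $\#J(\Q_p)/2J(\Q_p)=\#J[2](\Q_p)$. If $P$ has type $i$, then $P-P_i$ lies in the identity component. So each type gives at most $\frac12\#J[2](\Q_p)$ coverings $\xi_P$. If $P$ has type $1$, then $P-P_1$ is trivial on the genus-$2$ component, so it reduces into the $1$-dimensional toric part. Hence type $1$ gives at most $2$ coverings. The total number of coverings, divided by $\#J[2](\Q_p)$, is thus at most $1$ in general, and at most $34/64$ if $T$ is split.

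\emph{Step 2: integration.} Normalize $\ord s=-\lambda_1$. Then $T$ is the unramified torus $T_w$ for some $w$ in the stabilizer $W(D_5)$ of $\lambda_1$, which has order $1920$. Since $s(h)$ is fixed, $s$ lies in one coset of the $\Z_p$-points of $\ker(h)\subset\widetilde T_w$. So $t$ lies in a subset of $T_w(\Q_p)$ of volume $(1+O(1/p))/n_p$.

Outside a set of measure zero, $t$ is strongly regular. Then $a$ and $[t]$ determine $f$ up to translations and rotations, by Lemma~\ref{L:torelli}. These do not change the orbits, by Lemma~\ref{L:props}(b). Exactly $16$ roots have $\ord\alpha(t)=-1$, so $|\operatorname{disc}(t)|^{1/2}=p^8$. Integrating over the invariants with \eqref{E:jac}, and using Step 1, we obtain
\[
\vol(\cS')\le\frac{p^8}{n_p}\cdot\frac{1919+34/64}{1920}\,(1+O(1/p))=\frac{p^8}{n_p}\bigl(1-2^{-12}+O(1/p)\bigr).
\]

\emph{Step 3: reducing the level.} The set $\cS'$ is defined, uniformly in $p$, by a first-order formula in the language of valued fields, with parameter $a$. (The torus $T$ extends exactly when its Lie algebra contains an integral element with unit discriminant.) By the quantifier elimination of Pas \cite{Pa}, membership in $\cS'$ depends, for large $p$, only on the valuations and leading $p$-adic digits of a fixed finite set of polynomials in $(\theta,a)$.

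Pull these polynomials back to $G(\Z_p)^2$ along each of the $O(1)$ orbit maps onto $\cU_p$. We obtain functions of bounded degree. Scale each nonzero one so that its reduction is nonzero. Outside the zeros of these reductions, which have proportion $O(1/p)$, membership in $\cS'$ depends only on the class in $G(\F_p)^2$. So saturating $\cS'$ under the kernel of $G(\Z_p)^2\to G(\F_p)^2$ adds volume $O(p^7)$. Take $\cS_p(a)$ to be this saturation.
\end{proof}

\section{Transversality}\label{S:trans}

\subsection{The generic curve}

\begin{lemma}\label{L:nosection}
Let $k=\Q(\cF)$, and let $f$ be the generic point. There is no $G$-torsor over $k$ for which the corresponding twist of $Y$ has a $k$-point with invariant $[t]$.
\end{lemma}

\begin{proof}
Otherwise, by specialization, every $f\in\cF(\Q_p)$ in some dense Zariski open set would admit an inner form $G'\supset T$, and an involution $\theta$ of $G'$ over $K\otimes\Q_p$, inverting $T$ and satisfying $\theta\bar\theta=t$.

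Take $p$ inert in $K$. Let $w\in W$ be the longest element of a subsystem $D_4$, and let $\lambda$ be a coroot of this subsystem, so $w\lambda=-\lambda$. Take $s=\lambda(p)s_0$ in the split torus of $\widetilde G$ over $K\otimes\Q_p$, where $s_0$ is a general unit point with $\bar s_0=w(s_0)^{-1}$. Lemma~\ref{L:torelli} and Hilbert's Theorem 90 give a Zariski dense set of $f\in\cF(\Q_p)$ with such periods. For these $f$, the torus $T$ splits over $K\otimes\Q_p$, conjugation acts through $w$, and $\ord t=\lambda$.

The pair $(G',T)$ is the twist of $(G_0,T)$ by some $T$-torsor $\cE$. The involutions of $G'$ inverting $T$ form a $T$-torsor of class $2[\cE]$. This class vanishes, since $T$ splits over a quadratic extension. So $\theta=r\theta'$, with $\theta'$ defined over $\Q_p$ and $r\in T(K\otimes\Q_p)$. Then $t=r/\bar r$, so $\lambda=(1-w)\ord r$. The right side pairs evenly with every root of $D_4$, whereas $\lambda$ does not.
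\end{proof}

\subsection{Normal spaces to Borel orbits}

Let $\theta\in Y(\Q)=V(K)$. Let $O=B\theta\subset V_K$, let $n$ be its codimension, and let $\mathcal N$ be its normal space at $\theta$. Call a set $I$ of $n$ positive roots a \emph{frame at $\theta$} if the vectors $e_{-\alpha}\cdot\theta$, for $\alpha\in I$, form a $K$-basis of $\mathcal N$.

\begin{definition}
Call $\theta$ \emph{free} if for each simple root $\beta$ there are disjoint frames $I,I'$ at $\theta$ such that some positive root involving $\beta$ lies outside $I\cup I'$.
\end{definition}

\begin{proposition}\label{P:free}
There is a thin subset of $\cF(\Q)$ such that, for $f$ outside it, every $\theta\in Y(\Q)$ with invariant $[t]$ is free.
\end{proposition}

\begin{proof}
There are finitely many pairs $(O,O')$ of geometric $B$-orbits in $V$. Remove a proper closed subset of $\cF$ so that $t$ is strongly regular, and so that $[t]$ is a regular value of the invariant on each $O\times O'$. The fiber above $[t]$ in $Y$ is a $G$-orbit, so it meets each $O\times O'$ transversally. Hence the map
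\begin{equation}\label{E:surj}
\bigoplus_{\alpha>0}Ke_{-\alpha}\longrightarrow\mathcal N\oplus\overline{\mathcal N}
\end{equation}
is surjective.

Fix $\beta$, and let $Q\supset B$ be the maximal parabolic subgroup omitting it. Suppose that the kernel of \eqref{E:surj} is not contained in $\operatorname{Lie}Q$. Then we can choose $2n$ root vectors mapping to a basis, while avoiding some root that involves $\beta$. By Laplace expansion, they split into a set $I$ giving a basis of $\mathcal N$ and a set $I'$ giving a basis of $\overline{\mathcal N}$. The root vectors are defined over $\Q$, so $I'$ is also a frame, as required.

It remains to treat the other case. Let $R\subset Y$ be the constructible set of points $y$ such that
\[
\{Z\in\fg:Z\cdot y\text{ is tangent to the $(B\times B)$-orbit of }y\}\subset\operatorname{Lie}Q.
\]
Let $F_y$ be the image in $G/Q$ of $\{g:g^{-1}y\in R\}$. Divide the latter set into finitely many smooth pieces, on each of which $g^{-1}y$ stays in one $(B\times B)$-orbit. On each piece the map to $G/Q$ has zero differential. So $F_y$ is finite.

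Consider the geometric $G$-orbits of pairs $(y,Q')$, where $y$ has invariant $[t]$ and $Q'\in F_y$. They form a finite \'etale cover of a dense open subset of $\cF$. A point $\theta\in R(\Q)$ gives a rational point of this cover above $f$. So it suffices to show that the cover has no point over $k=\Q(\cF)$.

Suppose that it has one. The stabilizer of $(y,Q')$ is then a Galois-stable subgroup of $T[2]$. Since $W$ acts irreducibly on $\Lambda/2\Lambda$, this subgroup is trivial or all of $T[2]$. If it is trivial, the orbit is a $G$-torsor over $k$ mapping equivariantly to $Y$, contrary to Lemma~\ref{L:nosection}.

Otherwise $Q'\in(G/Q)^{T[2]}$. The tangent spaces of this projective variety are quotients of $\fg^{T[2]}=\operatorname{Lie}T$. So its components are $T$-orbits, and hence points. Thus $T\subset Q'$. The roots of $Q'$ then form a proper nonempty $W$-stable set, which is impossible.
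\end{proof}

\section{Counting involutions}\label{S:count}

\subsection{The setting}

Fix $M$ such that all primes $p>M$ are large. Fix compact sets $\Omega_\infty\subset Y(\R)$ and $\Omega_p\subset Y(\Q_p)$ for $p\le M$. Implied constants may depend on these choices. Let $a\in K$ be integral at primes $p>M$, and let $n_a$ be the part of $a\bar a$ supported on those primes. Assume that $n_a$ is squarefree and that $n_a\asymp N^2$. For $m\mid n_a$, define a subset of $Y(\ad_\Q)=V(\ad_K)$ by
\[
\Omega(a,m)=\Omega_\infty\times\prod_{p\le M}\Omega_p\times\prod_{p\mid m}\cS_p(a)\times\prod_{p\mid n_a/m}\cU_p\times\prod_{\text{other }p}Y(\Z_p).
\]
Since $G$ and $H_\theta$ are semisimple, $\vol Y(\Z_p)=1+O(p^{-2})$. So Section~\ref{S:vol} gives
\begin{equation}\label{E:vol}
\vol\Omega(a,m)\ll N^{16}\rho^{\omega(m)}C^{\omega(n_a/m)}\prod_{p\mid m}n_p^{-1}.
\end{equation}
Let $A\in T_0(\R)$ satisfy $\alpha(A)\ge1$ for all $\alpha>0$. Write $|A|$ for the largest value of a simple root on $A$. Put $A^I=\prod_{\alpha\in I}\alpha(A)$ and $\delta(A)=\prod_{\alpha>0}\alpha(A)$.

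\subsection{Away from the cusp}

We use the following case of \cite[Theorem 1.5]{EMMV}. Let $\theta\in V(K)$ and $g\in G(\ad_K)$, and let $H'$ be the simply connected cover of $H_\theta$. Let $\mu$ be the invariant probability measure on the image of $H'(\ad_K)g$ in $G(K)\backslash G(\ad_K)$. Give the image of $g^{-1}H'(\ad_K)g$ in $G(\ad_K)$ the Haar measure inducing $\mu$, and let $\mathfrak m$ be the measure of its intersection with a fixed compact neighborhood of $1$. Then, for smooth compactly supported $\Psi$,
\begin{equation}\label{E:emmv}
\Bigl|\int\Psi\,d\mu-\pi^+\Psi(g)\Bigr|\ll\mathfrak m^{\kappa}\|\Psi\|.
\end{equation}
Here $\kappa>0$ is a constant, and $\|\cdot\|$ is a fixed adelic Sobolev norm. This norm is bounded polynomially in terms of the level, finitely many derivatives, and the height of the support. The operator $\pi^+$ projects onto the functions invariant under the adelic points of the simply connected cover of $G$.

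\begin{proposition}\label{P:body}
There is $\eta>0$ such that, if $|A|\le N^\eta$ and $m\le N^\eta$, then
\[
\#\bigl(Y(\Q)\cap A\Omega(a,m)\bigr)\ll N^{16}\rho^{\omega(m)}C^{\omega(n_a/m)}.
\]
\end{proposition}

\begin{proof}
Let $\cK\subset G(\ad_K)$ be the product of a compact symmetric neighborhood of $1$ at infinity, the groups $\cK_p$ for $p\mid m$, and the groups $G(\cO_K\otimes\Z_p)$ for $p\nmid m$. Then $\Omega^+=\cK\,\Omega(a,m)$ also satisfies \eqref{E:vol}. Let $\psi_0$ be the product of a fixed bump function at infinity and the indicator function of the finite part of $\cK$, normalized to have integral $1$. Put $\Psi(g)=\sum_{\gamma\in G(K)}\psi_0(A^{-1}\gamma gA)$. By unfolding, the count is at most
\begin{equation}\label{E:unfold}
\sum_{\theta\in G(K)\backslash V(K)}\ \int_{H_\theta(\ad_K)\backslash G(\ad_K)}\mathbf 1_{A\Omega^+}(g^{-1}\theta)\int_{H_\theta(K)\backslash H_\theta(\ad_K)}\Psi(xg)\,dx\,dg.
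\end{equation}
The Tamagawa number of $H_\theta$ is $2$. So the inner integral is twice an average of integrals of the kind in \eqref{E:emmv}.

The group acting there stabilizes $g^{-1}\theta\in A\Omega^+$. The quantity $\mathfrak m$ is bounded by a product of local Tamagawa volumes on $H'$. These are $\ll|A|^C$ at infinity and bounded for $p\le M$. They are $\ll p^{-8}$ for $p\mid n_a$, by Lemma~\ref{L:p8}, and at most $1$ elsewhere. Thus
\[
\mathfrak m\ll|A|^CC^{\omega(n_a)}N^{-16},\qquad\|\Psi\|\ll(m|A|)^C.
\]
For small $\eta$, the error in \eqref{E:emmv} is therefore $O(1)$.

The center of the simply connected cover of $G$ is $\mu_3$. So $\pi^+\Psi$ is a linear combination, with bounded coefficients, of characters of $G(\ad_K)$ that come from Hecke characters of $K$ of order dividing $3$. Only those trivial on the finite part of $\cK$ occur. They are unramified outside $3m$, and trivial on the diagonal $\Z_p^\times$ for $p\mid m$. There are $\ll\prod_{p\mid m}n_p$ such characters. Hence the inner integral in \eqref{E:unfold} is $\ll\prod_{p\mid m}n_p$.

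By the Hasse principle for the adjoint groups $H_\theta$, distinct $G(K)$-orbits in $V(K)$ lie in distinct adelic orbits. So \eqref{E:unfold} is $\ll\vol(\Omega^+)\prod_{p\mid m}n_p$. Now apply \eqref{E:vol}.
\end{proof}

\subsection{In the cusp}

\begin{proposition}\label{P:cusp}
For every $\varepsilon>0$, the number of free points in $Y(\Q)\cap A\Omega(a,1)$ is
\[
\ll_\varepsilon\delta(A)\,|A|^{-1}N^{16}(N|A|)^\varepsilon.
\]
\end{proposition}

\begin{proof}
In this proof, $w$ runs over the places of $K$, with normalized absolute values $|\cdot|_w$ and residue fields of size $q_w$. Cover $\Omega(a,1)$ by $2^{\omega(n_a)}$ products $\prod_w\Omega_w$ of compact sets, where $\Omega_w$ is $G(\cO_w)$-stable for finite $w$, and equals $V(\cO_w)$ or $V_p^*$ above $p>M$. Since $C^{\omega(n_a)}\ll N^\varepsilon$, it suffices to treat one product. It also suffices to count the points on one $B$-orbit $O$, of codimension $n$. Let $A_w=A$ for infinite $w$, and $A_w=1$ otherwise.

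The orbit $O$ has a $K$-point, and $B$ is split solvable. So there are $B$-eigenfunctions $\chi=(\chi_1,\dots,\chi_r)\colon O\to\Gm^r$ such that $\chi$ is smooth and surjective, and its fibers are the $U$-orbits. There is also a nowhere vanishing $B$-eigenform
\[
\phi_O=\phi_\chi\wedge\frac{d\chi_1}{\chi_1}\wedge\dots\wedge\frac{d\chi_r}{\chi_r}
\]
of top degree, where $\phi_\chi$ is $U$-invariant on the fibers. By the Lie--Kolchin theorem, the boundary of $O$ is the zero set in $O\cup\partial O$ of a $B$-eigenfunction $\Phi$, which on $O$ is a constant times a monomial in the $\chi_i^{\pm1}$. Call a finite place $w$ \emph{good} if $\Omega_w=V(\cO_w)$ and all these data have good reduction at $w$. There are $O(1)+\omega(n_a)$ other places.

\emph{Step 1: normal Jacobians.} For each set $I$ of $n$ positive roots, define
\[
\psi_I\colon O\times\Aff^I\to V,\qquad(\theta,x)\mapsto\Bigl(\prod_{\alpha\in I}\exp(x_\alpha e_{-\alpha})\Bigr)\cdot\theta.
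\]
Let $j_I(\theta,x)$ be its Jacobian with respect to $\phi_O\wedge dx$ and an invariant $K$-form on $V$. So $I$ is a frame at $\theta$ exactly when $j_I(\theta,0)\neq0$. Put
\[
j_w(\theta)=\max_I\frac{|j_I(\theta,0)|_w}{|A_w^I|_w}.
\]
For finite $w$, this is the volume of the image of $\fg(\cO_w)$ in the normal space, so it is $B(\cO_w)$-invariant. For infinite $w$, it is comparable to the volume of the image of $\Ad(A)$ applied to a unit ball. So it changes by a bounded factor under $AbA^{-1}$, for $b$ in a fixed compact subset of $B(K_w)$.

If $I$ is a frame at $\theta\in O(K)$, the product formula gives $\prod_wj_w(\theta)\ge(A^I)^{-2}$. Suppose that $\theta$ is free. Take $I,I'$ for a simple root $\beta$ with $\beta(A)=|A|$. The geometric mean of the two bounds gives
\begin{equation}\label{E:lower}
\prod_wj_w(\theta)\ge(A^{I\cup I'})^{-1}\ge|A|/\delta(A).
\end{equation}

\emph{Step 2: local integrals.} Let $x$ range over the box $|x_\alpha|_w\le|\alpha(A_w)|_w^{-1}$. Then $\psi_I$ maps $O(K_w)\cap A_w\Omega_w$ into $A_w\Omega_w^+$, where $\Omega_w^+=\Omega_w$ for finite $w$, and $\Omega_w^+$ is a fixed compact set for infinite $w$. Where $j_I\ne0$, the map $\psi_I$ has fibers of bounded size. Also $j_I(\theta,x)$ is a polynomial of bounded degree in $x$, so its mean absolute value on the box is $\gg|j_I(\theta,0)|_w$. The change of variables formula gives, uniformly in $w$,
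\begin{equation}\label{E:tube}
\int_{O(K_w)\cap A_w\Omega_w}j_w\,|\phi_O|\ll\vol(\Omega_w^+).
\end{equation}

Now let $w$ be good. The points where some $\chi_i$ is not a unit reduce into $\partial O$. Their images under $\psi_I$ reduce into a fixed subvariety of $V$ of dimension at most $41$. So these points contribute only $O(1/q_w)$ to \eqref{E:tube}. On the remaining points, $j_w=1$ and each fiber of $\chi$ has $\phi_\chi$-volume $1$.

\emph{Step 3: points with a given pattern.} The \emph{pattern} of $\theta\in O(K)$ records the numbers $|\chi_i(\theta)|_w$ and $j_w(\theta)$ for all $w$: exactly at finite places, and up to a dyadic interval at infinite places. Call $w$ \emph{active} if it is not good, or if some $|\chi_i(\theta)|_w\ne1$. A good active place divides the nonzero number $\Phi(\theta)$, whose height is $\ll(N|A|)^C$. So it has $q_w\ll(N|A|)^C$.

Fix a pattern, and let $Z_w\subset O(K_w)\cap A_w\Omega_w$ be the set of points matching it at $w$. The pattern leaves $O(1)$ possibilities for $\chi(\theta)\in(K^\times)^r$. Fix one, and let $O_\chi$ be the fiber above it. The group $U$ acts transitively on both the rational and the adelic points of $O_\chi$, and unipotent groups have Tamagawa number $1$. Choose a fundamental domain $\mathcal D$ for $U(\ad_K)/U(K)$ that is bounded at infinity and integral at finite places. Averaging over $\mathcal D$ and unfolding gives
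\[
\#\Bigl(O_\chi(K)\cap\prod_wZ_w\Bigr)\le\vol_{\phi_\chi}\Bigl(O_\chi(\ad_K)\cap\mathcal D\prod_wZ_w\Bigr).
\]

The set $A^{-1}\mathcal DA$ is bounded. For infinite $w$, let $Z_w^+=AB_wA^{-1}Z_w$, where $B_w$ is a large fixed compact subset of $B(K_w)$. For finite $w$, let $Z_w^+=Z_w$, which is $B(\cO_w)$-stable. At each active place, move the fiber by $T_0(\cO_w)$, or by a compact neighborhood of $1$ in $T_0(K_w)$ if $w$ is infinite. This moves $\chi$ through a set of multiplicative measure $\gg1$, and changes fiber volumes by bounded factors. So the local fiber volume is $\ll\vol_{\phi_O}(Z_w^+)$. Inactive places contribute $1$.

If the pattern is that of a free point, \eqref{E:lower} now bounds the number of points with this pattern by
\[
\ll\prod_{w\text{ active}}C\vol_{\phi_O}(Z_w^+)\ \ll\ \frac{\delta(A)}{|A|}\prod_{w\text{ active}}C\int_{Z_w^+}j_w\,|\phi_O|.
\]

\emph{Step 4: summation.} At each place, the sets $Z_w^+$ for different local patterns have bounded overlap. Sum over patterns using Step 2, with $\Omega_w$ enlarged at infinity. The total is
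\[
\ll\frac{\delta(A)}{|A|}\,C^{\omega(n_a)}n_a^8\prod_{q_w\ll(N|A|)^C}\Bigl(1+\frac C{q_w}\Bigr).
\]
The last product is at most a power of $\log(N|A|)$.
\end{proof}

\section{Proof of the main theorem}\label{S:proof}

We use Ekedahl's sieve, in the version for boxes with unequal sides \cite[Lemma 5.1]{Po}. It says that, for a closed subset of $\cF$ of codimension at least $2$, the set of $f$ reducing into it modulo some prime $p>M$ has upper density tending to $0$ as $M\to\infty$.

\subsection{Local solubility}

Outside a closed subset of $\cF$ of codimension at least $2$, the curve $X$ is smooth or has a single node, so it is geometrically irreducible. If $p$ is large and $f\bmod p$ avoids this subset, then $X(\Q_p)\ne\emptyset$ by the Weil bound and Hensel's lemma. By the sieve, the density of everywhere locally soluble curves is the product of the local densities, and these are $1-O(p^{-2})$. Each local density is positive, including the real one. Indeed, there are smooth curves in the unit box with $c_{00}=0$, and solubility of smooth curves is an open condition. This proves Theorem~\ref{T:main}(a).

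\subsection{Emptiness of the Selmer set}

The coefficient $a$ lies in a fixed lattice in $K$ that agrees with $\cO_K$ at large primes. For $\Ht(f)\le N$ it takes $O(N^2)$ values, each for $O(N^{18})$ polynomials $f$. Fix $\varepsilon_0>0$. After discarding a set of $f$ of upper density less than $\varepsilon_0$, we may assume the following, for a suitable $M$.

\begin{enumerate}[\upshape(i)]
\item \emph{The polynomial $f$ is transverse at each $p>M$ dividing $a\bar a$.} For each $p$, there are $O(N^2/p^2)$ nonzero $a$ with $p^2\mid a\bar a$. The failure of \eqref{E:general} is handled by the sieve.
\item \emph{For $p\le M$, the polynomial $f$ lies in a fixed compact subset of $\cF^\circ(\Q_p)$ on which $t$ is strongly regular. The same holds over $\R$ for $N^{-4}f(Nx,Ny)$.} Here we remove small neighborhoods of sets of measure zero. In particular, $n_a\asymp N^2$.
\item \emph{The polynomial $f$ lies outside the thin set of Proposition~\ref{P:free}.} A thin set is contained in sets of arbitrarily small density defined by finitely many congruences \cite[Theorem 3.6.2]{Se}.
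\item \emph{Let $L=\log\log N$, and let $m$ be the product of the primes $p\mid n_a$ with $p\le N^{1/L^2}$. Then $L/2\le\omega(m)\le2L$ and $\omega(n_a/m)\le L^{1/2}$.} The first condition holds for almost all $a$ by Tur\'an's variance estimate in $K$. The second holds because the mean of $\omega(n_a/m)$ is $O(\log L)$. In particular, $m\le N^{2/L}$.
\end{enumerate}

Fix $a$. Let $\mathcal Y_a\subset Y(\Q)$ be the union of the orbits attached to the elements $\xi\in\Sel^{(2)}(X_f)$, for the remaining $f$ with this coefficient. By (iii), all points of $\mathcal Y_a$ are free.

Over a local field, the points of $Y$ with invariant in a compact subset of the strongly regular locus can be moved by $G$ into a fixed compact set. This is because there are finitely many orbits with each invariant, and they vary in locally trivial families. Rescaling $(x,y)$ does not change $[t]$. So (ii) provides compact sets $\Omega_\infty$ and $\Omega_p$, for $p\le M$, that are independent of $N$ and $a$ and meet all the relevant local orbits. Enlarge them by a neighborhood of $1$ in $G(\R)$ and by $G(\Z_p)$, respectively.

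At each $p>M$, the covering $\xi$ has the form $\xi_P$, so Proposition~\ref{P:good} or Proposition~\ref{P:saving} applies. Hence, for each $\theta\in\mathcal Y_a$, the set of $g\in G(\ad_\Q)$ with $g^{-1}\theta\in\Omega(a,m)$ has measure $\gg1$. Stabilizers have order at most $64$. Therefore
\[
\#\bigl(G(\Q)\backslash\mathcal Y_a\bigr)\ll\int_{G(\Q)\backslash G(\ad_\Q)}\#\bigl(\mathcal Y_a\cap g\,\Omega(a,m)\bigr)\,dg.
\]
The split group $G$ has class number $1$. Bound the integral by one over a Siegel set, enlarging $\Omega_\infty$ again to absorb the bounded factors. We obtain
\[
\#\bigl(G(\Q)\backslash\mathcal Y_a\bigr)\ll\int\#\bigl(\mathcal Y_a\cap A\Omega(a,m)\bigr)\,\delta(A)^{-1}\,d^\times A.
\]
Use Proposition~\ref{P:body} for $|A|\le N^\eta$, and Proposition~\ref{P:cusp}, with $\varepsilon$ small, for $|A|>N^\eta$. Since $\int\delta(A)^{-1}d^\times A$ converges, (iv) gives
\[
\#\bigl(G(\Q)\backslash\mathcal Y_a\bigr)\ll N^{16}\bigl(\rho^{L/2}C^{\sqrt L}+N^{-\eta/2}\bigr)=o(N^{16}),
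\]
uniformly in $a$.

An orbit determines $[t]$, and $a$ and $[t]$ leave at most three possibilities for $[s]$. There are $O(N^2)$ possibilities for $b$. By Lemma~\ref{L:torelli}, these data determine $f$. Summing over the $O(N^2)$ values of $a$, we find that only $o(N^{20})$ of the remaining $f$ have $\Sel^{(2)}(X_f)\neq\emptyset$. Since $\varepsilon_0$ was arbitrary, this proves Theorem~\ref{T:main}(b). \qed

\end{document}
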